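\documentclass[11pt,a4paper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{convention*}{Convention}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\conv}{\operatorname{conv}}
\newcommand{\sign}{\operatorname{sign}}
\newcommand{\pos}{\operatorname{pos}}
\newcommand{\tp}{\tilde p}
\newcommand{\tq}{\tilde q}

\title{Connectivity of Flip Graphs in Small Corank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The \emph{corank} of $n$ points spanning $\RR^d$ is $r=n-d-1$. The bistellar flip graph of triangulations is known to be connected for $r\le 3$, and there is a disconnected example with $r=10$. A companion graph has as vertices the \emph{generic one-element extensions} of a hyperplane arrangement in $\RR^r$, or equivalently the fine tilings of a $d$-dimensional zonotope with $d+r$ generators. It is known to be connected for $r\le3$, and Liu gave a disconnected example with $r$ very large.

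For arrangements in general position we find the exact threshold. In rank $r=4$ the flip graph of extensions is always connected, with diameter $O(n^7)$. In every rank $r\ge5$ it can have exponentially many components, and so can the extension space. Thus the extension space conjecture fails already in rank $5$, while its connectivity part holds in rank $4$ for general position.

For triangulations we obtain the following. (i) All lifting triangulations of $d+5$ points in general position in $\RR^d$ are connected by flips. (ii) There are sets of $d+6$ points in convex and general position whose flip graph has $2^{\Omega(d)}$ components. The case of non-lifting triangulations of $d+5$ points is not settled here.
\end{abstract}

\section{Introduction}

Can any two triangulations of a point set be transformed into each other by flips? In the plane the answer is yes, by Lawson \cite{L72}. Wagner and Welzl \cite{WW} strengthened this: the bistellar flip graph of $n$ points in general position in the plane is $(n-3)$-vertex connected. They point out that their method takes connectedness as an input, and that beyond the plane connectedness itself is the main question. In high dimension it fails, as Santos \cite{San00} discovered.

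There is a second parameter besides the dimension, namely the \emph{corank} $r=n-d-1$. It is the dimension of the secondary polytope, and it is the number $n-3$ in the theorem of Wagner and Welzl. For $r\le2$ all triangulations are regular \cite{Lee91}, so the flip graph is connected. For $r=3$, Azaola and Santos \cite{AS00} proved that it is $3$-vertex connected. For $r=4$, Khoury \cite{Kh26} recently established connectedness for eight points in $\RR^3$. On the negative side, the smallest corank we know of is $10$, attained by Santos' $17$ points in $\RR^6$ \cite{San06}.

This paper is about the gap between these values. We begin with the definitions.

\begin{definition}[triangulation, bistellar flip]
Let $P=\{p_1,\dots,p_n\}\subset\RR^d$ be in \emph{general position}, i.e., any $d+1$ points are affinely independent. A \emph{triangulation} of $P$ is a geometric simplicial complex that covers $\conv P$ and has its vertices in $P$ (points may be skipped). We identify faces with subsets of $[n]$.

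A set $Z$ of $d+2$ points has a Radon partition $Z=Z^+\cup Z^-$. It has two triangulations, $\{Z\setminus\{j\}\mid j\in Z^+\}$ and $\{Z\setminus\{j\}\mid j\in Z^-\}$. If a triangulation of $P$ contains one of them, replacing it by the other is a \emph{bistellar flip}.
\end{definition}

\begin{definition}[arrangement]
An \emph{arrangement} $\cA$ of \emph{rank} $r$ is a list of $n\ge r$ linear functions $b_1,\dots,b_n$ on $V\cong\RR^r$. Throughout, it is in \emph{general position}: any $r$ of the $b_i$ are linearly independent. Let $H_i:=\ker b_i$, and let $S$ be the unit sphere of $V$.

A \emph{line} is a great circle of $S$ lying in $r-2$ of the $H_i$. A \emph{vertex} is a point of $S$ lying in $r-1$ of them. An \emph{edge} is an arc of a line between consecutive vertices. For $\tau\subseteq[n]$ we put
\[
Q_\tau:=\{x\in V\mid b_i(x)\ge0\text{ for all }i\notin\tau\}.
\]
\end{definition}

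\begin{definition}[extension, flip graph of extensions]
An \emph{extension} of $\cA$ is a map $\sigma$ from the vertices to $\{+,-\}$ that agrees, on each line separately, with the sign of some linear function. Equivalently, antipodal vertices have opposite signs, and the positive vertices of each line are consecutive. An extension is \emph{linear} if a single linear function serves for all lines.

Two extensions differ by a \emph{flip} if they differ in exactly one antipodal pair of vertices. This defines the \emph{flip graph} of $\cA$.
\end{definition}

\begin{definition}[lifting triangulation]
The \emph{Gale arrangement} of $P$ consists of the coordinate functions $b_i(x)=x_i$ on the space $V\subset\RR^n$ of affine dependences of $P$. Its rank is the corank of $P$, and its vertices are the oriented Radon partitions. For an extension $\sigma$, let $T_\sigma$ be the complex generated by those $(d+1)$-sets $\tau$ for which all $r$ extreme rays of $Q_\tau$ are positive. The complexes $T_\sigma$ are the \emph{lifting triangulations} of $P$.
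\end{definition}

The linear extension $\sign\sum_i\omega_ix_i$ gives the regular triangulation with heights $\omega_i$.

\subsection{Results -- corank four}

\begin{theorem}\label{t:four}
The flip graph of every arrangement of $n$ hyperplanes in general position in $\RR^4$ is connected. Its diameter is $O(n^7)$.
\end{theorem}

\begin{corollary}\label{c:four}
\begin{enumerate}
\item[(i)] For $d+5$ points in general position in $\RR^d$, all lifting triangulations lie in one component of the bistellar flip graph. This component contains the regular triangulations.
\item[(ii)] The fine zonotopal tilings of a $d$-dimensional zonotope with $d+4$ generators in general position are connected by flips. So are \emph{all} triangulations of the associated Lawrence polytope, which has corank $4$.
\item[(iii)] The extension space of every uniform realizable oriented matroid of rank $4$ is connected.
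\end{enumerate}
\end{corollary}

\subsection{Results -- corank five and more}

\begin{theorem}\label{t:five}
For every $r\ge5$ there is an $n_0$ such that the following holds for all $k\ge1$, with $n=kn_0$.
\begin{enumerate}
\item[(i)] There is an arrangement of $n$ hyperplanes in general position in $\RR^r$ whose flip graph and whose extension space have at least $2^k$ components.
\item[(ii)] There is a set of $n$ points in convex and general position in $\RR^{n-r-1}$ with $2^k$ lifting triangulations in pairwise different components of the bistellar flip graph.
\end{enumerate}
\end{theorem}

So in general position, $4$ is exactly the largest value of $r$ for which connectivity always holds. This is true for extensions, for zonotopal tilings, and for lifting triangulations.

\subsection{Context -- oriented matroids and the extension space}\label{s:context}

A \emph{weak extension} of $\cA$ is a map $\rho\not\equiv0$ from the vertices to $\{+,-,0\}$ that agrees on each line with the sign of some linear function, possibly the zero function. Write $\rho\le\rho'$ if $\rho'$ agrees with $\rho$ wherever $\rho$ is nonzero. The order complex of this poset is the \emph{extension space}.

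By a theorem of Las Vergnas \cite[Sec.\,7.1]{BLSWZ}, weak extensions describe the one-element extensions of the oriented matroid of $b_1,\dots,b_n$ by an element that is neither a loop nor a coloop. Here $\rho$ vanishes on all vertices in $\bigcap_{i\in J}H_i$ iff the new element lies in the closure of $J$. Our extensions are the generic ones.

The \emph{extension space conjecture} asserted that this space is homotopy equivalent to an $(r-1)$-sphere. Sturmfels and Ziegler \cite{SZ93} proved it for $r\le3$, and Liu \cite{Liu20} disproved it by a random construction of very high rank. If hyperplanes are replaced by pseudohyperplanes, the space can be disconnected already for $r=4$, by Mn\"ev and Richter-Gebert \cite{MRG93}. Hence any proof of Thm.\,\ref{t:four} must use that the lines are straight.

We rely on the following known facts. The first combines Las Vergnas' theorem with the Topological Representation Theorem of Folkman and Lawrence.

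\begin{theorem}[{\cite[Sec.\,5.2, 7.1]{BLSWZ}}]\label{t:top}
For every extension $\sigma$ there is a tame $(r-2)$-sphere $\Sigma\subset S$ that meets every line in exactly two points. The complement $S\setminus\Sigma$ consists of two open balls, one containing the positive and the other the negative vertices.
\end{theorem}

\begin{theorem}[{\cite[Sec.\,9.6]{BLSWZ}, \cite{San02}}]\label{t:lift}
For every extension $\sigma$ of the Gale arrangement of $P$, the complex $T_\sigma$ is a triangulation of $P$.
\end{theorem}

\begin{theorem}[Bohne--Dress, see \cite{RGZ94}; \cite{San02,HRS00}]\label{t:BD}
Take $d+r$ vectors in general position in $\RR^d$. The following three flip graphs are isomorphic: that of the arrangement of coordinate hyperplanes in their space of linear dependences, that of the fine tilings of their zonotope, and that of the triangulations of their Lawrence polytope.
\end{theorem}

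\subsection{Approach}

The proof for rank $3$ in \cite{SZ93} sweeps the sphere $\Sigma$ towards a hyperplane $H$ of the arrangement. In rank $4$ such a sweep can get stuck on directed cycles. This is the non-Euclidean phenomenon of Edmonds, Fukuda and Mandel, see \cite[Sec.\,10.4--10.5]{BLSWZ} and \cite{San01}.

We do not try to remove these cycles directly. Instead we straighten the \emph{trace} of the extension on $H$, after which no cycles are left. The cycles may block flips in the trace. We exhibit two trace flips, each of which makes progress, and show that they cannot both be blocked.

The reason is a maximum principle for the angle between a stuck positive and a stuck negative point. It was suggested by the classical theorems of Bernstein and Alexandrov on saddle surfaces, where one maximizes a directional derivative; see \cite{HNY03} for a modern account. We use no result from that theory. In our setting the angle is at first defined only modulo $2\pi$, and a linking number argument makes it single-valued.

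In rank $5$ we use the extra room. Great circles in a $3$-sphere generically miss each other. This lets us build a frame of arcs whose ends all rest on other arcs, and give it either sign. Such a frame can never be taken apart by flips.

\subsection{Paper organization}

Sec.\,\ref{s:basic} collects basic lemmas. Sections \ref{s:fixed}--\ref{s:proof4} prove Thm.\,\ref{t:four}, and the Maximum Principle (Lemma \ref{l:max}) is their central step. Sec.\,\ref{s:cages} proves Thm.\,\ref{t:five} and depends only on Sec.\,\ref{s:basic}. Open problems are in Sec.\,\ref{s:open}.

\section{Extensions and Lifting Triangulations}\label{s:basic}

\begin{lemma}\label{l:linear}
Any two linear extensions are joined by at most $\binom n{r-1}$ flips.
\end{lemma}
\begin{proof}
Represent them by generic linear functions and interpolate linearly. The antipodal pairs of vertices change sign one at a time, each at most once.
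\end{proof}

\begin{lemma}[Convexity]\label{l:convex}
Let $Q=Q_\tau$ be a pointed cone, and let $v$ be a vertex in the relative interior of a face $F$ of $Q$ with $\dim F\ge2$. Then, on some line, $v$ lies in the interior of an arc shorter than $\pi$ whose ends are vertices in proper faces of $F$. If $v$ is an interior point of $Q$, this holds on every line through $v$.

In particular, if the extreme rays of $Q$ are positive in an extension, then all vertices in $Q$ are positive.
\end{lemma}
\begin{proof}
The span of $F$ is cut out by at most $r-2$ of the $r-1$ hyperplanes through $v$. So it contains a line through $v$. Since $Q$ is pointed, every such line meets $F$ in an arc as described. The last claim follows by induction on $\dim F$.
\end{proof}

For a dependence $x$, let $x^+$ and $x^-$ be the sets of indices where $x$ is positive and negative. Note that $x\in Q_\tau$ iff $x^-\subseteq\tau$.

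\begin{lemma}\label{l:faces}
Let $\sigma$ be an extension of the Gale arrangement of $P$.
\begin{enumerate}
\item[(i)] A set $\tau$ with $1\le|\tau|\le d+1$ is a face of $T_\sigma$ iff all vertices in $Q_\tau$ are positive.
\item[(ii)] If $\sigma'$ differs from $\sigma$ by a flip, then $T_{\sigma'}$ equals $T_\sigma$ or differs from it by a bistellar flip.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) If $\tau$ is contained in a $d$-simplex $\tau'$ of $T_\sigma$, then $Q_\tau\subseteq Q_{\tau'}$, and Lemma \ref{l:convex} applies.

Suppose $\tau$ is not a face. A relative interior point of the simplex $\tau$ lies in the relative interior of some face $\tau''\ne\tau$. Subtracting its two barycentric representations gives a dependence $x\ne0$ with $x^+\subseteq\tau''$ and $x^-\subseteq\tau$. A vertex $v$ of the closed cell of the arrangement that carries $x$ satisfies the same inclusions. Then $-v\in Q_{\tau''}$ is positive by the first part, so $v\in Q_\tau$ is negative.

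(ii) Let $v$ be the vertex that turns from positive to negative, and let $Z$ be its support. By definition, only the simplices $Z\setminus\{j\}$ with $j\in v^+$ can disappear, and only those with $j\in v^-$ can appear. The lost and the gained simplices cover the same region. Each simplex of the first kind overlaps each simplex of the second kind. Hence either all of them change or none does.
\end{proof}

Let $G_+$ be the union of the positive vertices and of the edges with two positive ends, and let $G_-:=-G_+$.

\begin{lemma}\label{l:unlinked}
In rank $4$, a closed curve in $G_+$ and a closed curve in $G_-$ have linking number $0$.
\end{lemma}
\begin{proof}
Each line has two edges whose ends differ in sign. These edges account for both points of the line on the sphere $\Sigma$ of Thm.\,\ref{t:top}. So $G_+$ lies in one of the two open balls and $G_-$ in the other. A closed curve in $G_+$ is therefore contractible in the complement of $G_-$.
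\end{proof}

\section{Flips with a Fixed Trace}\label{s:fixed}

\begin{convention*}
In Sections \ref{s:fixed}--\ref{s:proof4} we have $r=4$. We put $H:=H_n$ and $U:=\{x\in S\mid b_n(x)>0\}$.
\end{convention*}

The \emph{trace} of an extension $\sigma$ is its restriction to the vertices in $H$. Lines contained in $H$ are \emph{trace lines}. Each vertex $p\in H$ lies on two trace lines and on exactly one other line, which we call $\ell(p)$.

A line not in $H$ meets the closure of $U$ in a half circle, whose ends are antipodal vertices in $H$. We direct this half circle from its negative to its positive end. This makes the vertices and edges in $U$ a directed graph $D$, which depends only on the trace. The extensions with the given trace correspond to the ways of signing the vertices of $D$ such that no edge leads from a positive to a negative vertex.

\begin{definition}[stuck, blocked]
A positive vertex in $U$ is \emph{stuck} if it can be reached in $D$ from a directed cycle of positive vertices. A negative vertex in $U$ is \emph{stuck} if a directed cycle of negative vertices can be reached from it. A vertex $p\in H$ is \emph{blocked} if $\ell(p)\cap U$ contains stuck vertices of both signs.
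\end{definition}

\begin{lemma}\label{l:sweep}
\begin{enumerate}
\item[(i)] By at most $\binom n3$ flips that keep the trace, all positive vertices in $U$ that are not stuck can be made negative. The same holds with the signs exchanged.
\item[(ii)] Suppose $p\in H$ is not blocked, and changing the signs of $\pm p$ keeps the positive vertices consecutive on both trace lines through $p$. Then this change of the trace can be carried out by at most $\binom n3+1$ flips.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) The positive vertices that are not stuck induce an acyclic subgraph of $D$. No edge leads into it from a stuck positive vertex. So we can flip them one by one in a topological order. The other sign is symmetric.

(ii) By (i), we can give all vertices of $\ell(p)\cap U$ the same sign. Then both choices of sign for $\pm p$ are admissible on $\ell(p)$, and we flip $\pm p$.
\end{proof}

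On a directed half circle, every vertex of $U$ after a stuck positive vertex is again stuck and positive. For each half circle with such a vertex, take the closed arc from the first one to the positive end in $H$. Let $\Gamma_+\subseteq G_+$ be the union of these arcs. Define $\Gamma_-\subseteq G_-$ in the same way, using the arcs from the negative end to the last stuck negative vertex.

\begin{lemma}[No loose ends]\label{l:noends}
Every point of $\Gamma_+\cap U$ lies in the relative interior of one of the arcs forming $\Gamma_+$. The same holds for $\Gamma_-$.
\end{lemma}
\begin{proof}
A stuck positive vertex has a stuck positive in-neighbor in $D$. On the line through the two, it is not the first stuck positive vertex. The case of $\Gamma_-$ is symmetric.
\end{proof}

\section{Straightening the Trace}\label{s:trace}

\subsection{Coordinates}\label{s:coord}

Call the trace line in $H\cap H_{n-1}$ the \emph{base line}. Choose a generic linear function $s$ whose signs on the base line are those of $\sigma$. For a small $\varepsilon>0$ put
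\[
u_1:=b_{n-1}-\varepsilon s,\qquad u_2:=b_n,\qquad w_2:=b_{n-1},
\]
and add a function $w_1$ so that $(u_1,u_2,w_1,w_2)$ are coordinates on $V$. We will never flip a vertex of the base line, and these coordinates stay fixed from now on.

The \emph{axis} $A:=\{x\in S\mid u_1(x)=u_2(x)=0\}$ is a great circle in $H$ that contains no vertex. A point $x\in S\setminus A$ is determined by its \emph{time} and its \emph{position},
\[
\theta(x):=\arg\bigl(u_1(x),u_2(x)\bigr)\in\RR/2\pi\mathbb{Z},\qquad
\pos(x):=\frac{(w_1(x),w_2(x))}{\sqrt{u_1(x)^2+u_2(x)^2}}\in\RR^2 .
\]
The second coordinate of the position is the \emph{height}. The antipodal map adds $\pi$ to the time and negates the position. The hemisphere $U$ consists of the times in $(0,\pi)$, and $H\setminus A$ of the times $0$ and $\pi$.

The plane of points at time $0$ is the \emph{chart}. We identify its points with their positions. It contains one vertex from each antipodal pair in $H$. For small $\varepsilon$, these are the negative vertices of the base line, at height $0$, and the vertices with $b_{n-1}>0$, at positive heights. Since $s$ is generic, the positive heights are distinct.

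Every other trace line appears in the chart as a straight line, and its lowest vertex is on the base line. We call such lines \emph{steep}. A steep line has an upward unit direction $e_\alpha=(\cos\alpha,\sin\alpha)$ with \emph{inclination} $\alpha\in(0,\pi)$. The conditions on the trace now read:
\begin{equation}\label{e:mono}
\text{going up a steep line, one meets first negative vertices and then positive ones.}
\end{equation}
There may be no positive ones.

\subsection{The angle of a pair}

A \emph{pair} $(\tp,p)$ consists of a negative vertex $\tp$ and a positive vertex $p$ in the chart. It is \emph{wrong} if $p$ is lower than $\tp$. No vertex of the base line belongs to a wrong pair.

\begin{lemma}\label{l:angle}
For every pair there is a unique argument $\psi(\tp,p)\in\RR$ of the vector $p-\tp$ such that $|\psi(\tp,p)-\alpha|<\pi$ for the inclination $\alpha$ of every steep line through $p$ or $\tp$.
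\end{lemma}
\begin{proof}
Consider one such line. By \eqref{e:mono}, $p-\tp$ is not a negative multiple of $e_\alpha$. So it has a unique argument in $(\alpha-\pi,\alpha+\pi)$.

Each of the two vertices lies on a steep line. Hence it suffices to compare a line through $\tp$, of inclination $\alpha$, with a line through $p$, of inclination $\beta$. If they give different arguments, then the direction of $\tp-p$ lies strictly between $\alpha$ and $\beta$. So $\tp-p=a e_\alpha+b e_\beta$ with $a,b>0$. The two lines then cross in the vertex $p+be_\beta=\tp-ae_\alpha$. By \eqref{e:mono} this vertex is both positive and negative, a contradiction.
\end{proof}

We call $|\psi(\tp,p)-\pi/2|$ the \emph{excess} of the pair. A pair is wrong iff its excess is greater than $\pi/2$. The excess depends only on the two vertices, and not on the signs of the others.

\begin{definition}[extremal pair]
A wrong pair is \emph{extremal} if it has maximum excess and, subject to this, maximum length $|p-\tp|$.
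\end{definition}

\begin{lemma}[Two ways to make progress]\label{l:progress}
Let $(\tp,p)$ be extremal. Making $p$ negative preserves \eqref{e:mono}, and every pair created by this change has smaller excess than $(\tp,p)$. The same holds for making $\tp$ positive.
\end{lemma}
\begin{proof}
We treat $p$. The argument for $\tp$ is obtained by rotating the chart by $\pi$ and exchanging the signs. After a reflection in a vertical line we may assume that $\psi:=\psi(\tp,p)\in(\pi,2\pi)$.

Let $\beta$ be the inclination of a line through $p$, so that $\psi<\beta+\pi$. Suppose this line has a positive vertex $p'=p-te_\beta$ with $t>0$. Then $p'-\tp$ has an argument in $(\psi,\beta+\pi)$, and this argument is $\psi(\tp,p')$. This contradicts maximality. So $p$ is the lowest positive vertex on both of its lines, and \eqref{e:mono} is preserved.

The new pairs have the form $(p,p'')$. Only wrong ones matter, so let $p''-p$ have the argument $\gamma\in(\pi,2\pi)$.

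\emph{Case $\gamma<\psi$.} Then $\gamma<\beta+\pi$, so the new pair has angle $\gamma$. Its excess is smaller.

\emph{Case $\gamma=\psi$.} Then $p''-\tp$ has the same direction as $p-\tp$. Using a line through $\tp$ we get $\psi(\tp,p'')=\psi$. This pair is longer than $(\tp,p)$, which is impossible.

\emph{Case $\gamma>\psi$.} Then $p''-\tp$ has an argument $\gamma'\in(\psi,\gamma)$. By maximality, $\psi(\tp,p'')=\gamma'-2\pi$. If $\beta''$ is the inclination of a line through $p''$, it follows that $\gamma>\gamma'>\beta''+\pi$. So the new pair has angle $\gamma-2\pi\in(\gamma'-2\pi,0)$. Its excess is smaller than that of the old pair $(\tp,p'')$.
\end{proof}

\section{A Maximum Principle}\label{s:max}

A line not in $H$ misses the axis. It has exactly one point at each time $\theta$, with a position of the form $c\cos\theta+c'\sin\theta$ for some $c,c'\in\RR^2$. The difference $\Delta(\theta)$ of the positions of two such lines has the same form. This is where straightness enters:
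\begin{equation}\label{e:rot}
\begin{minipage}{0.85\textwidth}
If the two lines are disjoint, then $\arg\Delta$ is strictly monotone. Otherwise, $\arg\Delta$ is locally constant wherever $\Delta\neq0$.
\end{minipage}
\end{equation}
Indeed, the lines are disjoint iff $\Delta$ never vanishes, that is, iff its two coefficient vectors are linearly independent.

\subsection{Winding of strands}

A \emph{strand} is a path along edges that starts at time $0$, ends at time $\pi$, and has strictly increasing time. We parametrize strands by time.

Suppose a negative vertex $\tq$ and a positive vertex $q$ are both at time $\pi$. Then $(-q,-\tq)$ is a pair in the chart, and it has the same difference vector $\pos(q)-\pos(\tq)$. We put $\psi(\tq,q):=\psi(-q,-\tq)$.

\begin{lemma}[Winding]\label{l:wind}
Let $\gamma_+\subseteq G_+$ and $\gamma_-\subseteq G_-$ be strands. Let $\varphi(\theta)$ be the continuous argument of $\pos\gamma_+(\theta)-\pos\gamma_-(\theta)$ with $\varphi(0)=\psi(\gamma_-(0),\gamma_+(0))$. Then $\varphi(\pi)=\psi(\gamma_-(\pi),\gamma_+(\pi))$.
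\end{lemma}
\begin{proof}
Write $p:=\gamma_+(0)$ and $\tp:=\gamma_-(0)$. Write $\gamma_+(\pi)=-\tp'$ and $\gamma_-(\pi)=-p'$. Then $(\tp,p)$ and $(\tp',p')$ are pairs. We close both strands along trace lines, staying in $G_+$ and $G_-$, and we follow the argument of the difference. There are three phases.

(1) Keep $\gamma_-$ at $-p'$. Move $\gamma_+$ along the antipode of the segment that descends from $\tp'$ to the base line on a steep line, of inclination $\alpha$, say. The difference is $p'-\tp'+te_\alpha$ with $t\ge0$ increasing. Its argument, if started at $\psi(\tp',p')$, stays in $(\alpha-\pi,\alpha+\pi)$. At the end the difference points upwards, so the argument is in $(0,\pi)$.

(2) Let $m$ and $m'$ be steep lines through $p$ and $p'$. Move $\gamma_+$ along the base line, at time $\pi$, until it reaches $m$. Then move it along $m$ upwards to infinity, through the axis, and in the chart down to $p$.

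Meanwhile, move $\gamma_-$ along $m'$ downwards to infinity, through the axis, and in the chart up to the base line. Then move it along the base line to the foot of a steep line through $\tp$. By \eqref{e:mono}, the two routes lie in $G_+$ and $G_-$.

Each route crosses the axis once. In a small ball around the crossing point, replace the route by a detour that avoids the axis and on which time runs from $\pi$ to $2\pi$. The detour of $\gamma_+$ has large positive height, and that of $\gamma_-$ has large negative height. The detours do not change the linking number, and we traverse them simultaneously. Throughout this phase $\gamma_+$ is higher than $\gamma_-$, so the argument stays in $(0,\pi)$.

(3) Keep $\gamma_+$ at $p$, and move $\gamma_-$ up to $\tp$. As in (1), with the motion reversed, the argument ends at $\psi(\tp,p)$.

The three phases change the argument by $\psi(\tp,p)-\psi(\tp',p')$. So its total change along the two closed curves is $\varphi(\pi)-\psi(\tp',p')$. After a small perturbation that makes time strictly increasing, the curves form a closed braid with two strings around the axis. The linking number of such a braid is, up to sign, the winding number of the difference of the positions. It is $0$ by Lemma \ref{l:unlinked}.
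\end{proof}

\subsection{Angles between stuck points}

Let $\mathcal{Z}$ be the set of all $(\tq,q)\in\Gamma_-\times\Gamma_+$ with $\theta(\tq)=\theta(q)$. By Lemma \ref{l:noends}, every path in $\Gamma_+$ with increasing time can be continued in both directions to a strand in $\Gamma_+$. The same holds for $\Gamma_-$.

For $(\tq,q)\in\mathcal{Z}$ at time $\theta$, choose such strands through $\tq$ and $q$, and put
\[
\Psi(\tq,q):=\varphi(\theta),
\]
with $\varphi$ as in Lemma \ref{l:wind}. By its definition, this value depends only on the parts of the strands before time $\theta$. By Lemma \ref{l:wind}, it also depends only on the parts after time $\theta$. The earlier part of one strand through a point can be joined to the later part of another. Hence $\Psi$ does not depend on the choice of strands at all.

It follows that $\Psi$ varies continuously when $\tq$ and $q$ move simultaneously along arcs of $\Gamma_-$ and $\Gamma_+$. At times $0$ and $\pi$ it equals $\psi$.

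\begin{lemma}[Maximum Principle]\label{l:max}
If $\mathcal{Z}\neq\emptyset$, then $\Psi$ attains its maximum and its minimum at time $0$ or $\pi$. In particular, $|\Psi-\pi/2|$ is at most the largest excess of a pair in the chart.
\end{lemma}
\begin{proof}
The set $\mathcal{Z}$ is a finite union of compact intervals, one for each choice of two arcs with a common time, and $\Psi$ is continuous on each of them. So the maximum exists, and the set $\Theta\subseteq[0,\pi]$ of times at which it is attained is closed.

Let the maximum be attained by $(\tq,q)$ at a time $\theta\in(0,\pi)$. By Lemma \ref{l:noends}, the two points lie in the relative interiors of arcs of $\Gamma_-$ and $\Gamma_+$. Along these arcs $\Psi$ has an interior maximum. By \eqref{e:rot} it is then constant near $\theta$.

So $\Theta\cap(0,\pi)$ is open as well as closed in $(0,\pi)$. It is therefore empty or all of $(0,\pi)$. In both cases $\Theta$ contains $0$ or $\pi$. The minimum is treated in the same way.
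\end{proof}

\begin{lemma}\label{l:free}
If $(\tp,p)$ is extremal, then $p$ and $\tp$ are not both blocked.
\end{lemma}
\begin{proof}
By \eqref{e:mono}, the vertices of a wrong pair are not on a common trace line. So $\ell(p)$ and $\ell(\tp)$ are defined by four different hyperplanes, and by general position they are disjoint. Let $\Delta(\theta)$ be the position of $\ell(p)$ minus that of $\ell(\tp)$. Let $\chi(\theta)$ be its continuous argument with $\chi(0)=\psi(\tp,p)$. By \eqref{e:rot}, $\chi$ is strictly monotone.

Suppose both vertices are blocked, and let $\eta>0$ be small. At time $\eta$, the line $\ell(p)$ is in $\Gamma_+$ and the line $\ell(\tp)$ is in $\Gamma_-$. This gives an element of $\mathcal{Z}$ with $\Psi=\chi(\eta)$.

At time $\pi-\eta$, the line $\ell(p)$ is close to its negative end $-p$, so it is in $\Gamma_-$. Likewise $\ell(\tp)$ is in $\Gamma_+$. The difference vector is $-\Delta(\pi-\eta)=\Delta(-\eta)$. As $\eta\to0$, the value of $\Psi$ tends to $\psi(-p,-\tp)=\psi(\tp,p)$. So this element of $\mathcal{Z}$ has $\Psi=\chi(-\eta)$.

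Thus $\Psi$ takes values both above and below $\psi(\tp,p)$. One of them is farther from $\pi/2$ than $\psi(\tp,p)$ is. This contradicts Lemma \ref{l:max}.
\end{proof}

\section{Connectivity in Corank Four}\label{s:proof4}

\subsection{Proof of Thm.\,\ref{t:four}}

\begin{proof}
By Lemma \ref{l:linear}, it suffices to connect a given extension $\sigma$ to a linear one by $O(n^7)$ flips. Fix coordinates as in Sec.\,\ref{s:coord}. We proceed in rounds as long as there is a wrong pair.

In each round, take an extremal pair. By Lemma \ref{l:free}, one of its two vertices is not blocked. By Lemmas \ref{l:progress} and \ref{l:sweep}(ii), we can change the sign of this vertex and its antipode by $O(n^3)$ flips, keeping the rest of the trace.

The chosen pair disappears, and all new pairs have smaller excess. So the maximum excess never increases, and the chosen pair is never created again. The chart has $O(n^2)$ vertices, so after $O(n^4)$ rounds no wrong pair is left.

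Now some height $y_0>0$ separates the negative vertices of the chart, which lie below it, from the positive ones. So the trace is the sign of the linear function $f:=w_2-y_0u_1$. The function $f/b_n$ increases strictly along each directed half circle, because $f$ is positive at its positive end. Hence $D$ is acyclic, and no vertex is stuck.

By Lemma \ref{l:sweep}(i), we can make all vertices in $U$ negative. The result is the linear extension $\sign(f-Cb_n)$ for large $C$.
\end{proof}

\subsection{Proof of Cor.\,\ref{c:four}}

\begin{proof}
Part (i) follows from Lemma \ref{l:faces}(ii), and part (ii) from Thm.\,\ref{t:BD}.

For (iii), every weak extension lies below an extension: replace its zeros by the signs of a generic linear function. Moreover, two extensions that differ by a flip at $\pm v$ lie above a common weak extension, obtained by giving $\pm v$ the value $0$. So the extension space is connected whenever the flip graph is.
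\end{proof}

\section{Cages in Corank Five and More}\label{s:cages}

\subsection{Cages cannot be opened}

\begin{definition}[cage]
A \emph{cage} in an arrangement is a nonempty family of pointed cones $Q_\tau$ such that every extreme ray of every member lies in the interior of another member.
\end{definition}

\begin{lemma}\label{l:cage}
Fix a cage.
\begin{enumerate}
\item[(i)] The property of being positive on all vertices in the cones of the cage is constant on each component of the extension space, and on each component of the flip graph.
\item[(ii)] Suppose the arrangement is the Gale arrangement of $P$. The property of having $\tau$ as a face for all members $Q_\tau$ of the cage is constant on each component of the bistellar flip graph of $P$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) We show that a weak extension $\rho$ that is nonnegative on these vertices is positive on them. Then comparable weak extensions agree with respect to the property. So do extensions that differ by a flip, since they have a common lower bound.

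Suppose $\rho$ vanishes at a vertex in one of the cones. If $\rho$ is nonnegative at the ends of an arc shorter than $\pi$ on a line, and zero at an interior vertex, then it vanishes on the whole line. Applying Lemma \ref{l:convex} repeatedly, we find an extreme ray $v$ of that cone with $\rho(v)=0$.

This vertex $v$ is interior to another cone of the cage. So $\rho$ vanishes on every line through $v$. Let $J$ be the set of the $r-1$ hyperplanes through $v$. The new element of the oriented matroid then lies in the closure of $J\setminus\{j\}$ for every $j\in J$. Since $J$ is independent, these closures intersect in the closure of the empty set. So the new element is a loop and $\rho\equiv0$, a contradiction.

(ii) Let $T$ have the property. Consider a flip in $T$, and let $v$ be the vertex with support $Z$ such that the simplices $Z\setminus\{j\}$, $j\in v^+$, are removed. These simplices form the whole star of $v^-$ in $T$. The faces that disappear are exactly the faces containing $v^-$.

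Suppose a face $\tau$ belonging to the cage disappears. Then $v\in Q_\tau$. Let $Q_{\tau'}$ be any member of the cage that contains $v$. Then $\tau'$ is a face of $T$ containing $v^-$, so $\tau'\subseteq Z$. Thus the $r-1$ hyperplanes through $v$ are all among those that define $Q_{\tau'}$, and $v$ spans an extreme ray of $Q_{\tau'}$.

So $v$ spans an extreme ray of every member containing it. This contradicts the definition of a cage. Hence flips preserve the property, and since flips are reversible, they also preserve its failure.
\end{proof}

\subsection{A frame that supports itself}

Let $r\ge5$, let $\zeta$ be the last coordinate of $V=\RR^r$, and let $\Pi:=\ker\zeta$. We call a great circle \emph{good} for a smooth odd function $g$ on $S$ if $g$ has exactly two zeros on it, both simple. This property survives small motions of the circle and $C^1$-small changes of $g$.

Suppose all lines of an arrangement are good for $g$, and $g$ vanishes at no vertex. Then $\sign g$ is an extension.

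\begin{lemma}[Frame]\label{l:frame}
There are a finite family of arcs in $S\cap\Pi$, each shorter than $\pi$, and a smooth odd function $t$ on $S$ with the following properties.
\begin{enumerate}
\item[(a)] Each end of each arc lies in the relative interior of another arc.
\item[(b)] The function $t$ is positive on the arcs, and the great circles they span are good for $t$.
\item[(c)] Some four of the arcs are pairwise disjoint.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $X\subset S\cap\Pi$ be a sufficiently dense, generic finite set. Then every $x\in X$ is a positive combination $x=\sum_{i=1}^{r-1}a_id_i$ of other points $d_i\in X$ close to $x$.

For distinct $x,y\in X$, let $C_{xy}$ be the great circle through them. Since $\dim\Pi\ge4$ and $X$ is generic, two of these circles meet only in $\pm x$ for a shared point $x\in X$. This is the step that needs $r\geq 5$.

Choose linear functions $s_{xy}$ that are positive at $x$ and $y$. With an even partition of unity, patch together the functions $s_{xy}$ along the circles $C_{xy}$ and the functions $\langle x,\cdot\rangle$ in small neighborhoods of $\pm x$. This gives a smooth odd function $t$. On $C_{xy}$ it has the sign of $s_{xy}$, and it equals $s_{xy}$ near the two zeros.

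For $\eta>0$ and each $x\in X$, put
\[
x_0:=x,\qquad x_i:=x_{i-1}+\eta a_id_i\quad(1\le i\le r-1).
\]
Then $x_{r-1}=(1+\eta)x$. Let $I_{x,i}$ be the arc between the directions of $x_{i-1}$ and $d_i$. It has the direction of $x_i$ in its relative interior.

Every end of an arc is the direction of some $x_i$ with $1\le i\le r-1$. Here we use that each point $y\in X$ is the direction of $y_{r-1}$. This proves (a).

As $\eta\to0$, the arc $I_{x,i}$ tends to the short arc between $x$ and $d_i$. So (b) and (c) hold for small $\eta$.
\end{proof}

\subsection{From frames to cages}

\begin{lemma}\label{l:build}
There is an $n_0=n_0(r)$ such that for every $k\ge1$ there is an arrangement of rank $r$, in general position and with $kn_0$ hyperplanes, that has $k$ cages with the following properties.
\begin{enumerate}
\item[(i)] For every $s\in\{+,-\}^k$ there is an extension $\sigma_s$ that has sign $s_j$ on all vertices in the cones of the $j$-th cage.
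\item[(ii)] For every $i$, no $x\neq0$ satisfies $b_j(x)\ge0$ for all $j\ne i$.
\end{enumerate}
\end{lemma}
\begin{proof}
Take $k$ copies of the frame under generic rotations of $\Pi$. Circles of different copies are then disjoint. Using even cutoff functions, we obtain for each $s$ a smooth odd function $t_s$ that agrees near the circles of the $j$-th copy with $s_j$ times the corresponding copy of $t$.

\medskip\noindent\emph{Step 1: choice of directions.} Let $I$ be an arc with ends $y,z$, and let $L$ be its linear span. Let $\lambda_I$ be the linear function that vanishes on $L^\perp$ and has $\lambda_I(y)=\lambda_I(z)=1$. Then $\lambda_I>1$ in the relative interior of $I$. Fix $\mu>1$ such that $\lambda_I(y')>\mu$ whenever an end $y'$ of an arc lies in the relative interior of $I$. This $\mu$ does not depend on $k$.

For each $I$, choose a finite set $\Omega_I$ of linear functions of norm $1$ that vanish on $L$. Choose also linear functions $\kappa_{I,y}$ and $\kappa_{I,z}$, each zero at the indicated end and positive at the other end. We require that the set
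\[
B_{I,y}:=\{w\in V\mid\lambda_I(w)=\kappa_{I,y}(w)=0,\ \omega(w)\le1\text{ for all }\omega\in\Omega_I\},
\]
and likewise $B_{I,z}$, lies in the open ball of radius $\mu$.

This holds if the two functions $\kappa$ vanish on $L^\perp$ and $\Omega_I$ is dense enough. The condition is open, so we may choose all these functions generically, subject to the prescribed vanishing on $L$, $y$ or $z$. We use the same number $n_0$ of functions for each copy of the frame.

Consider any $r-2$ of the chosen functions. Their restrictions to $\Pi$ are generic elements of subspaces of $\Pi^*$ of dimension $r-3$ (for the $\omega$'s) or $r-2$ (for the $\kappa$'s). So the restrictions are linearly independent, unless all these subspaces are the same one of dimension $r-3$. In that case the functions are $r-2$ generic elements of the annihilator of some $L$.

In both cases the common kernel is $2$-dimensional. It meets $S$ in a great circle that either is not contained in $\Pi$ or is spanned by an arc. Circles of the first kind are good for $\zeta$. On circles of the second kind, $\zeta$ vanishes. Hence we can fix a small $\varepsilon>0$ such that all these circles are good for all the functions
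\[
g_s:=\zeta+\varepsilon t_s .
\]
On the arcs of the $j$-th copy, $g_s$ has sign $s_j$.

\medskip\noindent\emph{Step 2: thickening.} For $\delta>0$ put
\[
Q_I:=\{x\in V\mid\kappa_{I,y}(x)\ge0,\ \kappa_{I,z}(x)\ge0,\ \delta\lambda_I(x)-\omega(x)\ge0\text{ for all }\omega\in\Omega_I\}.
\]
For small $\delta$, this is the cone over the thin truncated prism $\conv\bigl((y+\delta B_{I,y})\cup(z+\delta B_{I,z})\bigr)$.

Consider an extreme ray of $Q_I$, say $y+\delta w$ with $\|w\|<\mu$. Let $I'$ be an arc of the same copy that has $y$ in its relative interior. For small $\delta$, both functions $\kappa$ of $I'$ are positive at $y+\delta w$. Moreover, for every $\omega'\in\Omega_{I'}$,
\[
\omega'(y+\delta w)=\delta\,\omega'(w)<\delta\mu<\delta\,\lambda_{I'}(y+\delta w).
\]
So the ray lies in the interior of $Q_{I'}$. Thus the cones of each copy have the defining property of a cage.

Let $b_1,\dots,b_n$ be the functions that define all the cones $Q_I$. As $\delta\to0$, they tend to the functions of Step 1, up to sign. So for small $\delta$, any $r-2$ of them cut out a great circle that is good for every $g_s$. Also, $g_s$ has sign $s_j$ on $S\cap Q_I$ for each arc $I$ of the $j$-th copy. Finally, by Lemma \ref{l:frame}(c), some four of the cones meet pairwise only in $0$.

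\medskip\noindent\emph{Step 3: general position.} All these properties survive a small perturbation of the $b_i$. So we may assume general position. Adding a small generic linear function to each $g_s$, we may also assume that no $g_s$ vanishes at a vertex. Then $\sigma_s:=\sign g_s$ satisfies (i).

For (ii), note that each $b_i$ is used for only one cone. So among the four cones above there are two that do not use it, and these two meet only in $0$.
\end{proof}

\subsection{Proof of Thm.\,\ref{t:five}}

\begin{proof}
(i) Take the arrangement of Lemma \ref{l:build}. The extension $\sigma_s$ is positive on the $j$-th cage iff $s_j=+$. By Lemma \ref{l:cage}(i), the $2^k$ extensions $\sigma_s$ lie in different components, both of the flip graph and of the extension space.

(ii) By Lemma \ref{l:build}(ii), the $b_i$ positively span $V^*$. So we can rescale them by positive factors to get $\sum_ib_i=0$. The map $x\mapsto(b_1(x),\dots,b_n(x))$ then identifies $V$ with the space of affine dependences of a set $P$ of $n$ points in $\RR^{n-r-1}$. Our arrangement is the Gale arrangement of $P$.

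The set $P$ is in general position because the arrangement is. It is in convex position because, again by Lemma \ref{l:build}(ii), no dependence has just one negative entry.

By Lemma \ref{l:faces}(i), the triangulation $T_{\sigma_s}$ contains all faces belonging to the $j$-th cage iff $s_j=+$. By Lemma \ref{l:cage}(ii), these $2^k$ triangulations lie in different components.
\end{proof}

\section{Discussion and Open Problems}\label{s:open}

\subsection{Non-lifting triangulations}

Not every triangulation of a point set is a lifting triangulation \cite{San02}. For arbitrary triangulations in general position, the smallest corank with a disconnected flip graph is now $4$ or $5$, and we have not decided which. By Cor.\,\ref{c:four}(i), a disconnected example of corank $4$ must have a component without any lifting triangulation. Our proof does not reach such components, since it needs a sign on every vertex.

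\subsection{General vs.\ special position}

General position was used at two essential places in the proof of Thm.\,\ref{t:four}. Only one line leaves $H$ at each vertex of the trace, and the two lines in Lemma \ref{l:free} are disjoint. Does the theorem hold for all arrangements of rank $4$?

\subsection{The homotopy type in rank four}

We have shown that the extension space in rank $4$ is connected, but not that it is homotopy equivalent to a $3$-sphere. This may require a version of the Maximum Principle for families of weak extensions.

\subsection{Vertex connectivity and diameter}

Now that connectedness is available in rank $4$, the Local Menger Lemma of \cite{WW} reduces vertex connectivity to pairs of extensions at distance $2$. What is the vertex connectivity of these flip graphs? Also, is their diameter $O(n^3)$, as it is for the linear extensions?

\subsection{Small examples}

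We have made no attempt to optimize $n_0$. What is the smallest $d$ for which $d+6$ points in $\RR^d$ can have a disconnected flip graph?

\end{document}
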